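\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cd}{cd}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{questintro}[thmintro]{Question}
\newcommand{\restatedname}{}
\newtheorem*{restatedinner}{\restatedname}
\newenvironment{restated}[1]{\renewcommand{\restatedname}{Theorem \ref{#1}}\begin{restatedinner}}{\end{restatedinner}}
\theoremstyle{definition}
\newtheorem{defnintro}[thmintro]{Definition}

\title[Real and integral Dehn functions]{Quadratic real Dehn functions and non-recursive integral Dehn functions}
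\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loops in the Cayley complex of a finitely presented group can be filled by $2$-chains with real, integral or field coefficients. We construct a group whose real homological Dehn function is at most quadratic, while the integral one has no recursive upper bound. In the same group, the number of cells needed to fill a loop has no recursive bound over any field. The exponent $2$ cannot be lowered.

We also show that any recursively enumerable set of primes occurs as the set of those $p$ for which loops have quadratic fillings modulo $p$. Finally, we prove that in every degree $k\geq 5$ a linear real isoperimetric inequality does not imply a linear integral one.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the dependence of the homological Dehn function of a group on the choice of coefficients. A linear bound on real fillings is known to force a linear bound on integral fillings. We show that a quadratic bound on real fillings forces no recursive bound on integral ones.

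Let $G$ be a group with a fixed finite presentation, and let $X$ be its Cayley $2$-complex. A word $w$ in the generators, of length $|w|$, traces a path from the identity, and we write $[w]\in C_1(X,\Z)$ for the corresponding cellular chain. We say that $w$ is \emph{null} if it represents $1\in G$; then $[w]$ lies in the group of cycles $Z_1(X,\Z)$. For $z\in Z_1(X,\Z)$ we set
\begin{align*}
\|z\|_\Z&=\min\{\|b\|_1 \mid b\in C_2(X,\Z),\ \partial b=z\}\ ,\\
\|z\|_\R&=\inf\{\|b\|_1 \mid b\in C_2(X,\R),\ \partial b=z\}\ ,
\end{align*}
where $\|b\|_1$ is the sum of the absolute values of the coefficients of $b$. Rational chains give the same infimum as real ones. For a field $K$, we let $\|z\|_{(K)}$ be the least number of cells in the support of a chain $b\in C_2(X,K)$ with $\partial b=z$.

\begin{defnintro}
The \emph{homological Dehn functions} of $G$ are
\[
\FA_*(n)=\max\{\|[w]\|_* \mid w\ \text{is null},\ |w|\leq n\}\ ,\qquad *=\Z,\ \R,\ (K)\ .
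\]
A function is \emph{subrecursive} if it is bounded above by a recursive function.
\end{defnintro}

Clearly $\FA_\R\leq \FA_\Z$ and $\FA_{(K)}\leq\FA_\Z$. Some authors maximize over all integral cycles of $\ell^1$-norm at most $n$. Such a cycle is a sum of loops of total length at most $n$, so our statements hold with either convention.

\subsection*{The gap between $\FA_\R$ and $\FA_\Z$}
The idea of varying the coefficients appears in~\cite[p.~81]{Gromov}, and Gersten asked whether $\FA_\R$ and $\FA_\Z$ always have the same growth (see the introduction of~\cite{LM}). Adapting a construction of Abrams, Brady, Dani and Young~\cite{ABDY}, Li and Manin proved that they do not. For every prime $q$ they found a group with $\FA_\R(n)=O(n^5)$ in which $\FA_\Z$ and $\FA_{(\F_q)}$ are at least exponential~\cite[Section 3]{LM}. As far as we know this is the largest gap in the literature, and it leaves room for a general estimate of $\FA_\Z$ in terms of $\FA_\R$, for instance by an iterated exponential. Our main result excludes every recursive estimate.

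\begin{thmintro}\label{main:thm}
There is a finitely presented group such that $\FA_\R(n)=O(n^2)$, while $\FA_\Z$ is not subrecursive. Moreover, $\FA_{(K)}$ is not subrecursive for any field $K$.
\end{thmintro}

By work of Gersten and Mineyev~\cite{Gersten,Mineyev}, the function $\FA_\R$ is linear exactly when $G$ is hyperbolic, and then $\FA_\Z$ is linear too. The same conclusion already follows from $\FA_\R(n)=o(n^2)$ (see Proposition~\ref{gap:prop}), so the quadratic bound in Theorem~\ref{main:thm} is optimal.

The functions $\FA_{(K)}$ count cells and disregard their weights; filling functions of this kind are studied in~\cite{KK,Weis}. The case $K=\Q$ of the theorem shows that the choice of a norm on the coefficients matters as much as the choice of the coefficients:

\begin{corintro}
There is a finitely presented group in which loops have rational fillings of at most quadratic $\ell^1$-norm, but do not have rational fillings with a recursively bounded number of cells.
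\end{corintro}

In the examples of Li and Manin, the $q$-th multiple of every loop has a polynomial integral filling. The gap can be made equally large in this setting:

\begin{thmintro}\label{multiple:thm}
For every integer $q\geq 2$ there is a finitely presented group such that $\|q[w]\|_\Z=O(|w|^2)$ for null words $w$, while $\FA_\Z$ is not subrecursive.
\end{thmintro}

\subsection*{Fillings modulo a prime}
The fillings in~\cite{LM} are small modulo every prime but one, whereas in Theorem~\ref{main:thm} they are large modulo every prime. Many other patterns occur:

\begin{thmintro}\label{primes:thm}
Let $P$ be a recursively enumerable set of primes. There is a finitely presented group such that $\FA_\R$ and $\FA_{(\F_p)}$, $p\in P$, are $O(n^2)$, while $\FA_\Z$ and $\FA_{(\F_p)}$, $p\notin P$, are not subrecursive.
\end{thmintro}

The implied constants depend on $p$. When $P$ consists of all primes we obtain:

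\begin{corintro}
Quadratic bounds on $\FA_\R$ and on every $\FA_{(\F_p)}$ do not imply that $\FA_\Z$ is subrecursive.
\end{corintro}

\subsection*{Linear inequalities in higher degree}
Suppose now that $G$ has a finite classifying space. We denote by $\FV^{k+1}_\Z(n)$ (resp.~$\FV^{k+1}_\R(n)$) the supremum, over integral $k$-cycles of $\ell^1$-norm at most $n$ in its universal cover, of the infimal $\ell^1$-norm of an integral (resp.~real) filling. Li and Manin separate real from integral fillings in every degree~\cite[Theorem A]{LM}, but their upper bounds are superlinear. So one could still hope that a \emph{linear} real inequality implies a linear integral one, as it does for $k=1$. This is not so:

\begin{thmintro}\label{linear:thm}
For all integers $k\geq 5$ and $d\geq 2$ there is a group with a finite classifying space such that $\FV^{k+1}_\R(n)=O(n)$, while $\FV^{k+1}_\Z(n)\geq n^d$ for all large $n$.
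\end{thmintro}

Our construction does not reach the remaining degrees.

\begin{questintro}
Let $k\in\{2,3,4\}$. If $\FV^{k+1}_\R$ is linear, must $\FV^{k+1}_\Z$ be linear?
\end{questintro}

\subsection*{Plan of the paper}
In Section~\ref{group:sec} we associate a finitely presented group to a suitable ring $R$. The group has several commuting endomorphisms, on which a Steinberg group over $R$ acts by conjugation.

In Section~\ref{upper:sec} we use this action to write a large multiple of a loop as a short signed sum of its translates, up to a quadratic error. This gives all the upper bounds.

In Section~\ref{lower:sec} we obtain the lower bounds from a representation in a group ring, and we deduce Theorems~\ref{main:thm}, \ref{multiple:thm} and~\ref{primes:thm} by choosing $R$. Section~\ref{linear:sec} is independent of the others and contains the proof of Theorem~\ref{linear:thm}.

\section{The group associated to a ring}\label{group:sec}
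All our rings are associative and unital. We call a ring $R$ \emph{admissible} if it is finitely presented and contains elements $\alpha_1,\alpha_2,\beta_1,\beta_2$ satisfying the Leavitt relations
\begin{equation}\label{leavitt:eq}
\beta_i\alpha_j=\delta_{ij}\ ,\qquad \alpha_1\beta_1+\alpha_2\beta_2=1\ .
\end{equation}
In this section we define the group in the following statement, whose proof occupies Sections~\ref{upper:sec} and~\ref{lower:sec}.

\begin{thm}\label{ring:thm}
For every admissible ring $R$ there is a finitely presented group $G$ with the following properties:
\begin{enumerate}
\item $\FA_\R(n)=O(n^2)$;
\item if a prime $p$ is invertible in $R$, then $\FA_{(\F_p)}(n)=O(n^2)$;
\item if $qR=0$ for an integer $q$, then $\|q[w]\|_\Z=O(|w|^2)$ for null words $w$;
\item if $K$ is a field and $K\otimes_\Z R\neq 0$, then $\FA_{(K)}$ and $\FA_\Z$ are not subrecursive.
\end{enumerate}
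\end{thm}

We need two auxiliary groups. The first is the Steinberg group $\Sigma=\St_6(R)$. It has generators $x_{ij}(r)$, where $1\leq i\neq j\leq 6$ and $r\in R$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(r')=x_{ij}(r+r')\ ,\qquad [x_{ij}(r),x_{kl}(r')]=1\quad (j\neq k,\ i\neq l)\ ,\\
[x_{ik}(r),x_{kj}(r')]=x_{ij}(rr')\quad (i\neq j)\ .
\end{gather*}
Krsti\'c and McCool proved that $\St_n(R)$ is finitely presented whenever $R$ is a finitely presented ring and $n\geq 4$~\cite{KM}. We fix a finite presentation of $\Sigma$, with generating set $S_\Sigma$. Let $\Sigma_k$ be the subgroup generated by the $x_{ij}(r)$ with $i,j\neq k$. It is finitely generated, since by the relations it suffices to let $r$ range over $1$ and the generators of $R$.

The group $\Sigma$ maps onto the group of $6\times 6$ matrices generated by the elementary ones, and so it acts on matrices by conjugation. Let $e_1,\dots,e_6$ be the diagonal matrix units. Then $\Sigma_k$ fixes $e_k$. We choose words $\omega_1=1,\omega_2,\dots,\omega_6$ and $\kappa$ in $S_\Sigma$ such that
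\begin{equation}\label{conj:eq}
\omega_ie_1\omega_i^{-1}=e_i\ ,\qquad \kappa e_1\kappa^{-1}=e_1+e_2\ .
\end{equation}
For $i>1$ one can take $\omega_i=x_{i1}(1)x_{1i}(-1)x_{i1}(1)$. To find $\kappa$, observe that
\[
U=\begin{pmatrix}\beta_1&0&0\\ \beta_2&0&0\\ 0&\alpha_1&\alpha_2\end{pmatrix}
\quad\text{has inverse}\quad
\begin{pmatrix}\alpha_1&\alpha_2&0\\ 0&0&\beta_1\\ 0&0&\beta_2\end{pmatrix}
\]
and conjugates $\mathrm{diag}(1,0,0)$ to $\mathrm{diag}(1,1,0)$. By the Whitehead lemma, $\mathrm{diag}(U,U^{-1})$ is a product of elementary matrices.

The second group supplies the loops that are hard to fill. By Mihailova's theorem~\cite{Mihailova}, the product $B$ of two free groups of rank two contains a finitely generated subgroup $A=\langle a_1,\dots,a_m\rangle$ with unsolvable membership problem. Choose a finite presentation of $B$ whose generators include the $a_i$, and set
\[
H=\langle B,\zeta \mid a_i\zeta a_i^{-1}\zeta^{-1},\ 1\leq i\leq m\rangle\ .
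\]
Let $Y$ be the generating set of this presentation.

Take two new letters $t,u$, put $S=Y\sqcup S_\Sigma\sqcup\{u\}$, and let $\mathcal F$ be the free group on $S\sqcup\{t\}$. We define endomorphisms $\psi,\theta_1,\dots,\theta_6$ of $\mathcal F$ by
\[
\psi(t)=u\ ,\qquad \psi(s)=tst^{-1}\quad (s\in S)\ ,\qquad \theta_i(v)=\omega_i\psi^2(v)\omega_i^{-1}\ .
\]
The group $G$ is the quotient of $\mathcal F$ by the following finitely many relations, in which $y,y'$ range over $S\cup\{t\}$:
\begin{enumerate}
\item[(R1)] $t^{-1}u$ commutes with $tst^{-1}$ and with $t^2st^{-2}$, for every $s\in S$;
\item[(R2)] the defining relations of $\Sigma$;
\item[(R3)] $\theta_i(y)$ commutes with $\theta_j(y')$, for $i\neq j$;
\item[(R4)] $\theta_k(y)$ commutes with a fixed finite generating set of $\Sigma_k$, for every $k$;
\item[(R5)] $\theta_1(y)\cdots\theta_6(y)$ commutes with $S_\Sigma$;
\item[(R6)] $\kappa\theta_1(y)\kappa^{-1}=\theta_1(y)\theta_2(y)$;
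\item[(R7)] the defining relations of $H$.
\end{enumerate}
The exponent sum of $t$ vanishes on every relator and on the image of $\psi$.

The next lemma says that $\psi$ induces a conjugacy idempotent of $G$, in the sense of Freyd and Heller~\cite{FH}, to whom the link between such maps and Thompson's group is due. We write $s_j=t^jst^{-j}$, and we let $Q<\mathcal F$ be generated by the $s_j$ with $s\in S$ and $j\geq 0$.

\begin{lemma}\label{psi:lemma}
In $G$, the element $t^{-1}u$ commutes with $s_j$ for all $s\in S$ and $j\geq 1$, and $\psi(v)=tvt^{-1}$ for all $v\in Q$. The maps $\psi$ and $\theta_i$ descend to endomorphisms of $G$, and $\psi^2(g)=t\psi(g)t^{-1}$ for all $g\in G$.
\end{lemma}
\begin{proof}
The first claim holds for $j=1,2$ by (R1), and the case $j=1$ reads $us_1u^{-1}=s_2$. Conjugating by $t^j$ gives $u_js_{j+1}u_j^{-1}=s_{j+2}$. Since $u\in S$, the claim follows by induction on $j$.

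Hence $us_ju^{-1}=s_{j+1}$ for $j\geq 1$, and so $\psi(s_j)=u^js_1u^{-j}=s_{j+1}$ for $j\geq 0$. This is the second claim. Every relator is conjugate in $\mathcal F$, by a power of $t$, to an element of $Q$. Thus $\psi$ sends relators to null words and descends to $G$, and so do the $\theta_i$. The last claim holds because $\psi(\mathcal F)\subseteq Q$.
\end{proof}

\section{Quadratic upper bounds}\label{upper:sec}
We now prove items (1), (2) and (3) of Theorem~\ref{ring:thm}. Here $X$ is the Cayley complex of the above presentation of $G$.

By an \emph{invariant seminorm} we mean a $G$-invariant subadditive function $f\colon Z_1(X,\Z)\to[0,\infty)$ with $f(0)=0$ and $f(-z)=f(z)$. Since there are finitely many orbits of $2$-cells, $f$ is bounded by a multiple of $\|\cdot\|_\Z$. The three items concern the invariant seminorms
\begin{equation}\label{three:eq}
\|z\|_\R\ ,\qquad \|z\|_{(\F_p)}\quad (p\ \text{invertible in}\ R)\ ,\qquad \|qz\|_\Z\quad (qR=0)\ .
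\end{equation}
We first bound them on the loops $\psi(w)$, and then on all loops.

Consider the $\Z G$-module of all functions $w\mapsto z(w)$ from null words to $Z_1(X,\Z)$. Those with $\|z(w)\|_\Z=O(|w|^2)$ form a submodule, and we denote the quotient by $M$. If $\eta$ is an endomorphism of $G$, we lift it to $\mathcal F$ and let $\langle\eta\rangle\in M$ be the class of $w\mapsto[\eta(w)]$. The following is a quantitative form of the additivity that underlies acyclicity arguments such as those of~\cite{BDH}.

\begin{lemma}\label{additive:lemma}
The class $\langle\eta\rangle$ does not depend on the lift, and $\langle g\eta g^{-1}\rangle=g\langle\eta\rangle$ for $g\in G$. If the images of $\eta$ and $\eta'$ commute, then their pointwise product satisfies $\langle\eta\cdot\eta'\rangle=\langle\eta\rangle+\langle\eta'\rangle$.
\end{lemma}
\begin{proof}
A change of lift modifies $\eta(w)$ by $|w|$ substitutions of bounded area. The second claim follows from the equality $[gvg^{-1}]=g[v]$ for null words $v$. For the third, lift $\eta\cdot\eta'$ by $y\mapsto\eta(y)\eta'(y)$. The image of $w$ is turned into $\eta(w)\eta'(w)$ by at most $|w|^2$ swaps of a word $\eta(y)^{\pm1}$ with a word $\eta'(y')^{\pm1}$, each of bounded area. As $\eta(w)$ is null, $[\eta(w)\eta'(w)]=[\eta(w)]+[\eta'(w)]$.
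\end{proof}

Set $z_i=\langle\theta_i\rangle$. By (R2) the group $\Sigma$ acts on $M$, and Lemma~\ref{additive:lemma} turns (R3)--(R6) into
\begin{equation}\label{module:eq}
\Sigma_k\ \text{fixes}\ z_k\ ,\qquad \Sigma\ \text{fixes}\ z_1+\dots+z_6\ ,\qquad \kappa z_1=z_1+z_2\ .
\end{equation}

\begin{lemma}\label{unipotent:lemma}
For all $i\neq j$ and all $l$, the map $r\mapsto (x_{ij}(r)-1)z_l$ from $R$ to $M$ is additive.
\end{lemma}
\begin{proof}
By~\eqref{module:eq} the map vanishes for $l\neq i,j$, and
\[
\mu(r):=(x_{ij}(r)-1)z_i=-(x_{ij}(r)-1)z_j\ .
\]
Choose $k\neq i,j$ and $r'\in R$. The element $x_{ik}(r')$ commutes with $x_{ij}(r)$ and fixes $z_j$, so it fixes $\mu(r)$. The element $x_{kj}(1)$ commutes with $x_{ij}(r)$ and fixes $z_i$, so it fixes $\mu(r)$ as well. Hence their commutator $x_{ij}(r')$ fixes $\mu(r)$, and
\[
\mu(r+r')=x_{ij}(r')\mu(r)+\mu(r')=\mu(r)+\mu(r')\ .\qedhere
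\]
\end{proof}

\begin{prop}\label{image:prop}
If $f$ is one of the seminorms in~\eqref{three:eq}, then $f([\psi(w)])=O(|w|^2)$ for null words $w$.
\end{prop}
\begin{proof}
We have $[\theta_2(w)]=\omega_2[\theta_1(w)]$, and $z_1=t\langle\psi\rangle$ by Lemma~\ref{psi:lemma}. It is therefore enough to bound $f([\theta_1(w)])=f([\theta_2(w)])$.

Write $\kappa=x_{i_1j_1}(r_1)\cdots x_{i_Lj_L}(r_L)$ in $\Sigma$, and let $h_l$ be the product of the first $l-1$ factors. By~\eqref{module:eq},
\begin{equation}\label{telescope:eq}
z_2=(\kappa-1)z_1=\sum_{l=1}^L h_l\,(x_{i_lj_l}(r_l)-1)z_1\ .
\end{equation}
Multiplying by $N=2L+1$ and using Lemma~\ref{unipotent:lemma}, we get
\[
Nz_2=\sum_{l=1}^L h_l\,(x_{i_lj_l}(Nr_l)-1)z_1\ .
\]
The right-hand side is a signed sum of $2L$ translates of $z_1$. Thus
\[
(2L+1)\,\|[\theta_1(w)]\|_\R\leq 2L\,\|[\theta_1(w)]\|_\R+O(|w|^2)\ .
\]
The quantity $\|[\theta_1(w)]\|_\R$ is finite, so it is $O(|w|^2)$.

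If $p$ is invertible in $R$, then every $r_l$ is divisible by $p$, so $z_2\in pM$ by~\eqref{telescope:eq} and Lemma~\ref{unipotent:lemma}. This means that $[\theta_2(w)]$ is congruent modulo $p$ to a cycle with an integral filling of norm $O(|w|^2)$. Similarly, if $qR=0$ then $qz_2=0$, which means that $\|q[\theta_2(w)]\|_\Z=O(|w|^2)$.
\end{proof}

To pass to arbitrary loops we use Guba's theorem that Thompson's group has quadratic Dehn function~\cite{Guba}. The two relations (R1) with $s=u$ are the standard presentation of this group on the generators $t^{-1},u^{-1}$.

\begin{lemma}\label{shift:lemma}
For every word $v$ and every $k\geq 1$, the word $t^k\psi(v)t^{-k}$ can be turned into $\psi(t^{k-1}\psi(v)t^{1-k})$ by applying $O((k+|v|)^2)$ relators.
\end{lemma}
\begin{proof}
Put $j=k-1$. By Lemma~\ref{psi:lemma} we can replace $t\psi(v)t^{-1}$ by $\psi^2(v)$, one letter of $v$ at a time, at cost $O(|v|)$. It remains to turn $t^j\psi^2(v)t^{-j}$ into $u^j\psi^2(v)u^{-j}$, and we may assume $j\geq1$.

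Let $c=u^{-1}t$ and $c_i=t^{-i}ct^i$. For $i\geq 1$ the element $c_i$ commutes with $u$, by the first claim of Lemma~\ref{psi:lemma}. Since $t=uc$, this gives $c_{i+1}=c^{-1}c_ic$ for $i\geq 1$, whence
\[
u^{-j}t^j=(ct^{-1})^jt^j=c\,c_1\cdots c_{j-1}=c\,(c_1c^{-1})^{j-1}c^{j-1}\ .
\]
Only the relations (R1) with $s=u$ enter this computation. By Guba's theorem, replacing the first word by the last one costs $O(j^2)$.

The last word has $O(j)$ factors $c^{\pm1},c_1^{\pm1}$. In $G$ these factors commute with $tQt^{-1}$, hence with $\psi^2(y)$ for every generator $y$. So moving them across $\psi^2(v)$ costs $O(j|v|)$.
\end{proof}

The last step is Gromov's reduction of loops to triangles, used in the same way in~\cite{CT}. Together with Proposition~\ref{image:prop}, it proves items (1), (2) and (3).

\begin{prop}
Let $f$ be an invariant seminorm. If $f([\psi(w)])=O(|w|^2)$ for null words $w$, then $f([w])=O(|w|^2)$ for null words $w$.
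\end{prop}
\begin{proof}
Let $g\in G$ be represented by a geodesic word $w$ of length $n$, in which $t$ has exponent sum $\varepsilon$. Then $v=t^nwt^{-n-\varepsilon}$ lies in $Q$, so by Lemma~\ref{psi:lemma} the word
\[
\nu(g)=t^{-n-1}\psi(v)t^{n+1+\varepsilon}
\]
represents $g$. Note that $[\nu(1)]=0$.

Let $g,h$ have length at most $n$, where $n\geq1$, and set $\Delta=\nu(g)\nu(h)\nu(gh)^{-1}$. The exponent sum of $t$ in $\Delta$ is zero. Hence a conjugate of $\Delta$ by a power of $t$ is freely equal to a product $\prod_{i=1}^3t^{k_i}\psi(v_i)t^{-k_i}$, where $k_i\geq 1$ and both $k_i$ and $|v_i|$ are $O(n)$. By Lemma~\ref{shift:lemma}, at cost $O(n^2)$ this product becomes a null word $w'=\psi(v')$ with $|v'|=O(n)$. The same lemma with $k=1$ turns $tw't^{-1}$ into $\psi(w')$. Our hypothesis applies to $w'$, so $f([\Delta])\leq Cn^2$ for a constant $C$.

Let $D_k$ be the maximum of $f([w]-[\nu(w)])$ over all words $w$ of length at most $2^k$. Cutting a word in half gives $D_{k+1}\leq 2D_k+C4^k$, and so $D_k=O(4^k)$. For null words $[\nu(w)]=0$, which concludes the proof.
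\end{proof}

We end the section by recalling the standard reason why the exponent $2$ is optimal.

\begin{prop}\label{gap:prop}
A finitely presented group with $\FA_\R(n)=o(n^2)$ is hyperbolic.
\end{prop}
\begin{proof}
Suppose that the group is not hyperbolic. By Bonk's detour criterion~\cite{Bonk}, there is a constant $C$ such that, for arbitrarily large integers $r$, some loop of length at most $Cr$ consists of a geodesic through a vertex $x$ and a path at distance at least $r$ from $x$. Let $a$ be the distance from the initial point of the geodesic, and let $b=\max\{0,r-d(x,\cdot)\}$. Consider the $1$-cochain whose value on an edge from $y$ to $y'$ is $\frac12(b(y)+b(y'))(a(y')-a(y))$. Its value on the loop is $r^2$. On the boundary of a $2$-cell of perimeter $\ell$ its absolute value is at most $\ell^2$, as one sees by subtracting a constant from $b$. So $\FA_\R(Cr)/r^2$ is bounded away from zero for these $r$.
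\end{proof}

\section{Non-recursive lower bounds}\label{lower:sec}
Our next goal is item (4) of Theorem~\ref{ring:thm}. We fix a field $K$ with $K\otimes R\neq 0$. We write $X_H$ for the Cayley complex of $H$, and $[w]_H\in C_1(X_H,K)$ for the chain traced by a word $w$ in $Y$. We start with a variation on the usual estimate of area by distortion (compare~\cite[Section 3]{LM}).

\begin{lemma}\label{H:lemma}
There is no recursive function $\varrho$ such that, for every null word $w$ of $H$, the cycle $[w]_H$ bounds a $K$-chain supported within distance $\varrho(|w|)$ of the identity.
\end{lemma}
\begin{proof}
Suppose that $\varrho$ exists. Let $b$ be a word in the generators of $B$ that represents an element of $A$, and let $w=b\zeta b^{-1}\zeta^{-1}$. Consider the linear map $C_1(X_H,K)\to K[A]$ that sends the $\zeta$-edge issuing from $g\in A$ to $g$, and all the other edges to $0$. It sends $[w]_H$ to $b-1$, and the boundary of each $2$-cell either to $0$ or to some $ga_i-g$.

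Thus $b-1$ is a linear combination of differences $ga_i-g$ with $g$ and $ga_i$ in the ball of radius $\varrho(|w|)$ of $H$. It follows that $1$ and $b$ are joined in the Cayley graph of $A$ by a path whose vertices lie in this ball. So $b$ is a product of at most $(2|Y|+1)^{\varrho(|w|)}$ elements $a_i^{\pm1}$. As $B$ has solvable word problem, this bound solves the membership problem for $A$, a contradiction.
\end{proof}

We are going to transfer fillings from $X$ to $X_H$ by means of a representation of $\mathcal F$. Let $D$ be the set of dyadic rationals in $[0,1)$. Let $V$ be the $K$-vector space whose basis is the set of finitely supported functions $D\to\{0,1,2\}$, and let $E=\End_K(V)$. We denote by $e\in E$ the coordinate projection onto the span of the functions that omit the value $2$. The maps $d\mapsto d/2$ and $d\mapsto (d+1)/2$ identify $D$ with its two halves. They give an identification $V=V\otimes V$, under which $e=e\otimes e$.

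By~\eqref{leavitt:eq}, the non-zero vector space $K\otimes R$ is isomorphic to the sum of two copies of itself, so its dimension is countably infinite. The same is true of the image and of the kernel of $e$. We can therefore fix an isomorphism $V\cong(K\otimes R)^6$ under which $e$ is the first projection. Then $6\times 6$ matrices over $R$ act on $V$, with $e_1=e$, and we obtain a homomorphism $\pi\colon\Sigma\to E^\times$.

Let $\Phi$ be the free group on $Y$, and let $W=\big(\bigoplus_{D}\Phi\big)\rtimes\Sym(D)$. We write an element $x\in W$ as $(x_d)_{d\in D}\cdot\sigma$ with $\sigma\in\Sym(D)$, and we call the $x_d$ its \emph{coordinates}. For $v\in\Phi$ we denote by $v^{(d)}$ the element $v$ placed at position $d$. The map $d\mapsto(d+1)/2$ induces an endomorphism $\iota$ of $W$, where permutations are extended by the identity on the left half of $D$.

We work in the group ring $\Lambda=E[W]$, in which $E$ commutes with $W$. For an idempotent $f\in E$, let $\varphi_f\colon\Lambda\to\Lambda$ be the additive map with $\varphi_f(ax)=(f\otimes a)\iota(x)$ for $a\in E$, $x\in W$. It is multiplicative, so
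\[
\Psi_f(g)=1+\varphi_f(g-1)
\]
defines an endomorphism of the group $\Lambda^\times$. The following properties are immediate:
\begin{enumerate}
\item[(a)] if $ff'=f'f=0$, then $\Psi_f$ and $\Psi_{f'}$ have commuting images, and their pointwise product is $\Psi_{f+f'}$;
\item[(b)] $(a\otimes1)\Psi_f(g)(a\otimes 1)^{-1}=\Psi_{afa^{-1}}(g)$ for every $a\in E^\times$.
\end{enumerate}

Put $\Psi=\Psi_e$. Let $\tau\in\Sym(D)$ map $[0,\frac14)$, $[\frac14,\frac12)$, $[\frac12,1)$ affinely onto $[0,\frac12)$, $[\frac12,\frac34)$, $[\frac34,1)$, and let $\tau_V\in E^\times$ be the induced operator. Conjugation by $\tau$ sends $\iota(x)$ to $\iota^2(x)$, and conjugation by $\tau_V$ sends $e\otimes a=(e\otimes e)\otimes a$ to $e\otimes(e\otimes a)$. Hence $T=\tau_V\tau\in\Lambda^\times$ satisfies
\begin{equation}\label{T:eq}
T\Psi(g)T^{-1}=\Psi^2(g)\qquad\text{for all}\ g\in\Lambda^\times\ .
\end{equation}
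We define $\rho\colon\mathcal F\to\Lambda^\times$ by
\[
\rho(t)=T\ ,\qquad \rho(u)=\Psi(T)\ ,\qquad \rho(s)=\Psi(\pi(s)\otimes 1)\ ,\qquad \rho(y)=\Psi(y^{(0)})\ ,
\]
for $s\in S_\Sigma$ and $y\in Y$. In particular,
\begin{equation}\label{Y:eq}
\rho(v)-1=(e\otimes 1)(v^{(1/2)}-1)\qquad\text{for all}\ v\in\Phi\ .
\end{equation}

\begin{lemma}\label{rho:lemma}
The homomorphism $\rho$ satisfies the relations \textup{(R1)--(R6)}.
\end{lemma}
\begin{proof}
Since $\rho(S)$ lies in the image of $\Psi$, equation~\eqref{T:eq} gives $\rho\circ\psi=\Psi\circ\rho$. It also shows that $\rho(tst^{-1})$ and $\rho(t^2st^{-2})$ lie in the image of $\Psi^2$, and that both $T$ and $\Psi(T)$ conjugate $\Psi^2(g)$ to $\Psi^3(g)$. This proves (R1), and (R2) is clear.

By (b) and~\eqref{conj:eq} we have $\rho\circ\theta_i=\Psi\circ\Psi_{e_i}\circ\rho$. Now (a) gives (R3). In view of (a) and (b), the relations (R4), (R5) and (R6) hold because, respectively, $\Sigma_k$ fixes $e_k$, the sum of the $e_i$ is the identity, and $\kappa e_1\kappa^{-1}=e_1+e_2$.
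\end{proof}

Item (4) follows at once from Lemma~\ref{H:lemma}, the inequality $\FA_{(K)}\leq\FA_\Z$, and the next result.

\begin{prop}
There is a constant $C$ with the following property. Let $w$ be a null word of $H$, and let $m=\|[w]\|_{(K)}$, computed in $X$. Then $[w]_H$ bounds a $K$-chain of $X_H$ supported within distance $|w|+C(m+1)$ of the identity.
\end{prop}
\begin{proof}
Let $N=\ker(\Phi\to H)$, and let $J\subseteq\Lambda$ be the span of the elements $a(n-1)x$ with $a\in E$, $n\in\bigoplus_D N$ and $x\in W$. Since $\bigoplus_DN$ is normal in $W$, this is a two-sided ideal, and $J^2$ is spanned by the elements $a(n-1)(n'-1)x$. Consider the $K$-linear map
\[
\delta\colon\Lambda\to E\otimes_K C_1(X_H,K)\ ,\qquad \delta(ax)=a\otimes\sum_{d\in D}[x_d]_H\ .
\]
For $n_d\in N$ we have $[n_dx_d]_H=[n_d]_H+[x_d]_H$, so
\begin{equation}\label{delta:eq}
\delta(a(n-1)x)=a\otimes\sum_{d\in D}[n_d]_H\ .
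\end{equation}
This does not depend on $x$, and therefore $\delta(J^2)=0$.

By Lemma~\ref{rho:lemma} and~\eqref{Y:eq}, we have $\rho(v)\in 1+J$ for every $v\in\ker(\mathcal F\to G)$. Hence $v\mapsto\delta(\rho(v)-1)$ is a homomorphism on this kernel. The kernel is the fundamental group of the Cayley graph of $G$, so $v\mapsto [v]$ identifies its abelianization with $Z_1(X,\Z)$. We obtain a $K$-linear map
\[
\lambda\colon Z_1(X,K)=Z_1(X,\Z)\otimes K\to E\otimes_KC_1(X_H,K)\ ,\qquad \lambda([v])=\delta(\rho(v)-1)\ .
\]
By~\eqref{Y:eq} and~\eqref{delta:eq}, $\lambda([w])=(e\otimes1)\otimes[w]_H$.

The boundary of a $2$-cell of $X$ is $[grg^{-1}]$, where $r$ is a relator and $g$ is a geodesic word. Its image under $\lambda$ is $\delta(\rho(g)(\rho(r)-1)\rho(g)^{-1})$, which vanishes unless $r$ is a relator of $H$. Suppose that it is. The element $\rho(g)$ is an $E$-linear combination of elements $x\in W$ whose coordinates have length at most $|g|$. By~\eqref{Y:eq}, $\rho(g)(\rho(r)-1)\rho(g)^{-1}$ is a sum of terms $a(xr^{(1/2)}x^{-1}-1)x'$ with such an $x$. The only non-trivial coordinate of $xr^{(1/2)}x^{-1}$ is $hrh^{-1}$, where $|h|\leq|g|$. So, by~\eqref{delta:eq}, $\lambda([grg^{-1}])$ is a sum of terms $a\otimes[hrh^{-1}]_H$ with $|h|\leq |g|$.

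Now take a $K$-filling of $[w]$ in $X$ with $m$ cells. By minimality the union of these cells and of the loop is connected, since any other component could be discarded. So all the cells lie within distance $|w|+Cm$ of the identity, where $C$ is the maximal length of a relator. Apply $\lambda$ to the boundary of the filling, and then apply a linear functional $E\to K$ that sends $e\otimes 1$ to $1$. This expresses $[w]_H$ as a linear combination of boundaries of cells of $X_H$ based within distance $|w|+Cm$ of the identity.
\end{proof}

The proof of Theorem~\ref{ring:thm} is complete, and it remains to choose the rings.

\begin{proof}[Proof of Theorems~\ref{main:thm} and~\ref{multiple:thm}]
Let $R_0$ be the ring with generators $\alpha_i,\beta_i$ and relations~\eqref{leavitt:eq}. An infinite-dimensional vector space over a field $K$ is isomorphic to the sum of two copies of itself, and any such isomorphism makes it a module over $K\otimes R_0$. Hence $K\otimes R_0\neq0$ for every $K$, and Theorem~\ref{main:thm} is the case $R=R_0$ of Theorem~\ref{ring:thm}. For Theorem~\ref{multiple:thm} take $R=R_0/qR_0$ and $K=\F_p$, where $p$ divides $q$.
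\end{proof}

Theorem~\ref{primes:thm} follows in the same way from the next lemma; the statement about $\FA_\Z$ comes from $K=\Q$.

\begin{lemma}
For every recursively enumerable set $P$ of primes there is an admissible ring $R$ such that every $p\in P$ is invertible in $R$, and $K\otimes R\neq 0$ for every field $K$ whose characteristic is not in $P$.
\end{lemma}
\begin{proof}
For $n\geq0$ put $b_n=a^nba^{-n}$ and $d_n=c^ndc^{-n}$. The group $\langle a,b,c,d\mid b_p=d_p,\ p\in P\rangle$ is an amalgam of two free groups. It is torsion-free, and $b_n\neq d_n$ for $n\notin P$. By Higman's theorem~\cite{Higman}, this recursively presented group embeds in a finitely presented group $\Gamma$. We obtain $R$ from $\Z\Gamma$ by adding generators $\alpha_i,\beta_i$, subject to~\eqref{leavitt:eq}, and generators $m,m',s,s',h,x,y,v,v'$, subject to the following relations:
\begin{gather*}
m'm=s's=1\ ,\qquad m\ \text{and}\ s\ \text{commute with}\ a\ \text{and}\ c\ ,\\
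hm=0\ ,\qquad xm=mb\ ,\qquad ym=md\ ,\\
hs=s(h+1)\ ,\qquad xs=saxa^{-1}\ ,\qquad ys=scyc^{-1}\ ,\\
vh+v'(x-y)=1\ .
\end{gather*}
The elements $m_n=s^nm$ are left invertible, and by induction $hm_n=nm_n$, $xm_n=m_nb_n$ and $ym_n=m_nd_n$. For $p\in P$ the last relation gives $m_p=p\,vm_p$. Hence $1\in pR$.

Suppose that the characteristic of $K$ is not in $P$. We describe a non-zero module over $K\otimes R$. Let $\mathcal V=\bigoplus_{n\geq0}\mathcal V_n$, where each $\mathcal V_n$ is a copy of the free $K\Gamma$-module of countably infinite rank. Let $s$ shift $\mathcal V_n$ to $\mathcal V_{n+1}$, let $m\colon \mathcal V\to \mathcal V_0$ be an isomorphism of $K\Gamma$-modules, and let $m',s'$ be left inverses. Let $h,x,y$ act on $\mathcal V_n$ as $n,b_n,d_n$.

If $n\in P$, set $v=1/n$ and $v'=0$ on $\mathcal V_n$. If $n\notin P$, then $d_n^{-1}b_n$ has infinite order, so $b_n-d_n$ is injective on $\mathcal V_n$; in this case set $v=0$ and let $v'$ be a $K$-linear left inverse of $b_n-d_n$. Finally, define $\alpha_i,\beta_i$ by a linear isomorphism $\mathcal V\cong \mathcal V\oplus \mathcal V$. All the relations are satisfied.
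\end{proof}

\section{On linear isoperimetric inequalities}\label{linear:sec}
This section uses none of the notation of Sections~\ref{group:sec}--\ref{lower:sec}. Its starting point is the observation of Bestvina and Mess~\cite{BM} that a reflection group built on the projective plane has smaller cohomological dimension over $\Q$ than over $\Z$.

Suppose that a group $W$ acts freely and cocompactly on a cell complex $X$, and let $\phi\colon W\to\Z$ be a homomorphism. We choose an oriented representative $\sigma$ of each orbit of cells, and we define the \emph{height} of $g\sigma$ to be $\phi(g)$. The heights of a cell and of its faces differ by a bounded amount. For a possibly infinite integral chain $c$, let $c_{\leq h}$ be its restriction to the cells of height at most $h$. We say that $c$ is \emph{ascending} if the heights of its cells are bounded below, and there is $C>1$ such that $\|c_{\leq h}\|_1\leq C^h$ for all large $h$. Boundaries of ascending chains are ascending. So are products, if heights are added.

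\begin{lemma}\label{building:lemma}
There are a group $W_0$ with $\cd_\Q W_0\leq 2$, acting freely and cocompactly on a contractible $3$-complex $Z$, a homomorphism $W_0\to\Z$, ascending chains $c_2,c_3$, and finitely supported cocycles $\xi_2,\xi_3$ with values in $\F_2$, such that
\[
\partial c_3=2c_2\ ,\qquad \xi_2(c_2)=\xi_3(c_3)=1\ .
\]
Here the subscripts are the degrees.
\end{lemma}
\begin{proof}
Let $L$ be a flag triangulation of $\R P^2$ with vertex set $S$, and let $N=2|S|$. Let $\Gamma$ be the graph product of the groups $\Gamma_s=(\Z/N)^2$, $s\in S$, over the $1$-skeleton of $L$. For a possibly empty simplex $T$ of $L$ set $\Gamma_T=\prod_{s\in T}\Gamma_s$. The order complex $Z$ of the poset of cosets $g\Gamma_T$ is contractible~\cite{Davis}. The kernel $W_0$ of $\Gamma\to\prod_{s\in S}\Gamma_s$ acts on it freely and cocompactly.

The star $D$ of the vertex $\{1\}$ is the cone over the barycentric subdivision of $L$, and every $3$-simplex of $Z$ lies in exactly one translate of $D$. Cochains of $(D,\partial D)$ extend by zero to $Z$, compatibly with coboundaries, and $H^3(D,\partial D;\Z)=\Z/2$. Hence, if $\gamma$ is the cochain dual to a $3$-simplex, then $2\gamma=\delta\alpha$ for a finitely supported integral cochain $\alpha$. Over $\Q$, the coboundary is therefore onto the finitely supported $3$-cochains. By duality, the map $\partial\colon C_3(Z,\Q)\to C_2(Z,\Q)$ of finitely generated free $\Q W_0$-modules is split injective, and so $\cd_\Q W_0\leq2$.

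We define heights by a variant of the states of Jankiewicz, Norin and Wise~\cite{JNW}. Let $\omega=(\omega_s)_{s\in S}\colon\Gamma\to(\Z/N)^S$ be the homomorphism that sends $(i,j)\in\Gamma_s$ to the vector with entry $i$ at $s$, entry $0$ at the neighbours of $s$, and entry $j$ elsewhere. Let $f$ be the indicator function of $0\in\Z/N$. We define $\phi\colon\Gamma\to\Z$ by $\phi(1)=0$ and
\[
\phi(gx)-\phi(g)=f(\omega_s(gx))-f(\omega_s(g))\qquad (x\in\Gamma_s)\ .
\]
These increments sum to zero around the relations of each $\Gamma_s$. They also do so around the commutation relations, because $\omega_s$ vanishes on $\Gamma_{s'}$ when $s'$ is adjacent to $s$. So $\phi$ is well defined. As $\omega$ vanishes on $W_0$, we have $\phi(g_0g)=\phi(g_0)+\phi(g)$ for $g_0\in W_0$. Thus $\phi$ is a homomorphism on $W_0$, and the heights of the cells of $gD$ differ from $\phi(g)$ by a bounded amount.

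Let $w=s_1\cdots s_n$ be a reduced word in the right-angled Coxeter group of $L$. Set $g_0=1$ and $g_i=g_{i-1}x_i$, where $x_i=(-\omega_{s_i}(g_{i-1}),1)\in\Gamma_{s_i}$, and put $\hat w=g_n$. Swapping two consecutive commuting letters just swaps the corresponding $x_i$, so $\hat w$ only depends on the element $w$. It follows that $\widehat{ws}\in\hat w\Gamma_s$ for all $w$ and $s$. By the normal form theorem for graph products, $w\mapsto\hat w$ is injective.

We claim that $\phi(\hat w)\geq n/2-|S|$. The $i$-th step increases $\phi$ by $1$, unless $\omega_{s_i}(g_{i-1})=0$, in which case it leaves $\phi$ unchanged. Each occurrence of a letter $s$ resets $\omega_s$ to $0$, and each letter that does not commute with $s$ adds $1$ to it. There is at least one such letter between two consecutive occurrences of $s$. So an occurrence of $s$ leaves $\phi$ unchanged only if it is the first one, or if at least $N$ letters separate it from the previous one. This happens at most $|S|(1+n/N)=|S|+n/2$ times in total, which proves the claim.

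Let $[D]$ be the sum of the $3$-simplices of $D$, arbitrarily oriented, and let $c_3=\sum_w\hat w[D]$. By the claim, $c_3$ is ascending. Since $L$ is a closed surface, $\partial[D]=\sum_sD_s$ modulo $2$, where $D_s$ is the sum of the triangles of $\partial D$ that contain the vertex $\Gamma_s$. The group $\Gamma_s$ fixes $D_s$, so the terms $\hat wD_s$ and $\widehat{ws}D_s$ cancel modulo $2$. Hence $\partial c_3=2c_2$ for an ascending chain $c_2$.

Finally, let $\gamma$ be dual to a $3$-simplex of $D$, and let $2\gamma=\delta\alpha$ as above. Then $\gamma(c_3)=\pm1$ and $2\alpha(c_2)=\delta\alpha(c_3)=\pm2$. We let $\xi_2,\xi_3$ be the reductions of $\alpha,\gamma$ modulo $2$.
\end{proof}

\begin{restated}{linear:thm}
For all integers $k\geq 5$ and $d\geq 2$ there is a group with a finite classifying space such that $\FV^{k+1}_\R(n)=O(n)$, while $\FV^{k+1}_\Z(n)\geq n^d$ for all large $n$.
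\end{restated}
\begin{proof}
Let $F$ be the free group on $x,y$, mapped to $\Z$ by $x,y\mapsto1$, and let $\mathcal T$ be its Cayley tree. The difference $\ell$ of the rays $x^\infty$ and $y^\infty$ is an ascending $1$-cycle. Let $\xi_1$ be the $\F_2$-valued cocycle dual to one of its edges. The group $W=W_0^2\times F^{k-5}$ acts on $X=Z^2\times\mathcal T^{k-5}$, and we let $\phi\colon W\to\Z$ be the sum of the homomorphisms on the factors. Set
\[
c=(c_2\times c_3-c_3\times c_2)\times\ell^{k-5}\ ,\qquad \xi=\xi_2\times\xi_3\times\xi_1^{k-5}\ .
\]
The first factor of $c$ equals $\frac12\partial(c_3\times c_3)$, so $c$ is an ascending integral $k$-cycle, say with constant $C$. Moreover $\xi(c)=1$.

Let $A$ be the free group on $a_1,a_2$. Choose a power $\Theta$ of the automorphism $a_1\mapsto a_1a_2$, $a_2\mapsto a_1$ such that $|\Theta^h(a_1)|\geq C^{(d+1)h}$ for all $h\geq 0$. We set $G=A\rtimes W$, where $g\in W$ acts as $\Theta^{\phi(g)}$. This group has a finite classifying space, and $\cd_\Q G\leq 1+2+2+(k-5)=k$.

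Maps between finitely generated free $\Z G$-modules are bounded for the $\ell^1$-norms. So, up to multiplicative constants in the argument and in the value, and up to a linear term, we can compute the filling functions with any resolution $P_*$ of $\Z$ by such modules. Since $\cd_\Q G\leq k$, the module $\partial (P_k\otimes\Q)$ is projective, so the cycles form a projective direct summand of $P_k\otimes\Q$. There is thus a $\Q G$-linear map $P_k\otimes\Q\to P_{k+1}\otimes\Q$ that sends every cycle to a filling of it. This map is bounded, which gives $\FV^{k+1}_\R(n)=O(n)$.

For the lower bound we choose a specific resolution. Let $G$ act on $A=G/W$, and on $X$ through $W$. Let $I\subseteq\Z[A]$ be the augmentation ideal, and let $P_*$ be the tensor product of the complex $I\hookrightarrow\Z[A]$ with $C_*(X,\Z)$:
\[
P_j=\big(\Z[A]\otimes C_j(X,\Z)\big)\oplus\big(I\otimes C_{j-1}(X,\Z)\big)\ .
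\]
This is a free resolution of $\Z$ over $\Z G$, with basis $1\otimes\sigma$ and $(a_i-1)\otimes\sigma$, where $\sigma$ ranges over the orbit representatives. If $\sigma'$ is a cell of height $h$ and $v\in A$, then the element $(v-1)\otimes\sigma'$ of the second summand has norm $|\Theta^{-h}(v)|$.

Fix a large $h$ and put $v=\Theta^h(a_1)$. The boundary of the element $(v-1)\otimes c_{\leq h}$ of $I\otimes C_k(X,\Z)$ is the cycle
\[
z=\big((v-1)\otimes c_{\leq h}\ ,\ -(v-1)\otimes\partial (c_{\leq h})\big)\in P_k\ .
\]
As $c$ is a cycle, the heights of the cells of $\partial (c_{\leq h})$ differ from $h$ by a bounded amount. Therefore $\|z\|_1\leq C'C^h$, with $C'$ independent of $h$.

Suppose that $z=\partial(b_0,b_1)$. The first component of this equality is $(1\otimes\partial) b_0+b_1=(v-1)\otimes c_{\leq h}$. Since $\xi$ is a cocycle and $\xi(c_{\leq h})=1$ for large $h$, we get
\[
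(1\otimes\xi)(b_1)=v-1\qquad\text{in}\ \F_2[A]\ .
\]
The support of $\xi$ is finite. So the left-hand side is a sum of at most $\|b_1\|_1$ differences $a'-a$, where $a,a'\in A$ are at distance at most a constant $C''$. These pairs must connect $1$ to $v$, whence
\[
\|b_1\|_1\geq |v|/C''\geq C^{(d+1)h}/C''\ .
\]
This holds for every large $h$. Hence $\FV^{k+1}_\Z(n)$ is eventually at least a positive multiple of $n^{d+1}$, and the theorem follows.
\end{proof}

\end{document}
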